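\documentclass{amsart}

\usepackage{mathtools,amssymb,enumerate,microtype}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\title{Homological stability for simple surfaces in a 4-manifold}
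\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Spaces of locally flat surfaces with cyclic knot group in a simply connected $4$-manifold are shown to be homologically stable with respect to the genus. The same follows for the groups of homeomorphisms preserving such a surface.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the following spaces of surfaces. Our $4$-manifolds are topological and our surfaces are locally flat. We write $\Homeo_\partial(M)$ for the group of homeomorphisms of $M$ fixing $\partial M$ pointwise, and $\Homeo_\partial(M,F)$ for the subgroup preserving a surface $F$. Such groups are made into simplicial groups by taking singular simplices.

\begin{definition}
A \emph{simple pair} $(M,F)$ consists of a compact simply connected $4$-manifold $M$ and a compact connected oriented surface $F \subset M$, such that $F \cap \partial M = \partial F \neq \varnothing$ and the \emph{knot group} $\pi \coloneqq \pi_1(M \setminus F)$ is cyclic. The \emph{space of surfaces of type $F$} is
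\[\cS(M,F) \coloneqq \Homeo_\partial(M)/\Homeo_\partial(M,F).\]
\end{definition}

Its vertices are the surfaces $F' \subset M$ with $(M,F') \cong (M,F)$ rel boundary, and its path components are their ambient isotopy classes.

To increase the genus, pick a component of $\partial F$. At a point lying over it, take the connected sum of $(\partial M,\partial F) \times [0,1]$ with the unknotted torus $(S^4,T^2)$. Gluing $g$ copies of the result to $(M,F)$ gives a simple pair $(M_g,F_g)$ with the same knot group. Here $M_g \cong M$, and $F_g$ is $F$ with $g$ trivial handles added. Extension by the identity defines a stabilization map
\[s \colon \cS(M_g,F_g) \lra \cS(M_{g+1},F_{g+1}).\]

\begin{theorem}\label{thm.main}
For every cyclic group $\pi$ there is a constant $c$ such that, for all simple pairs with knot group $\pi$, the map $s_* \colon H_k(\cS(M_g,F_g)) \to H_k(\cS(M_{g+1},F_{g+1}))$ is an isomorphism for $g \geq c(k+1)^2$. If $\pi$ is trivial, it is an isomorphism for $g \geq c(k+1)$.
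\end{theorem}

\begin{remark}
Harer's theorem \cite{harer} can be read as homological stability for surfaces in $\bR^\infty$. Cantero and Randal-Williams extended it to smooth surfaces in simply connected manifolds of dimension at least $5$ \cite{crw}. This left open dimension $4$, where surfaces knot; see the discussion of dimension hypotheses in the introduction of \cite{palmer}. The earlier results in dimension $4$ that are closest to ours concern the existence and uniqueness of surfaces with cyclic knot group, and so lie in homological degree zero. Among them are those of Lee and Wilczy\'nski \cite{lw}, Sunukjian \cite{sunukjian}, and Conway and Powell \cite{cp}.
\end{remark}

We give two corollaries. The first is the case $(M,F) = (D^4,D^2)$, with $\pi = \bZ$.

\begin{corollary}
The $k$th homology group of the space of unknotted surfaces of genus $g$ in $D^4$, bounded by the standard circle, is independent of $g$ for $g \geq c(k+1)^2$.
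\end{corollary}

The second concerns the symmetries of a surface, and is proven in Section \ref{sec.applications}.

\begin{corollary}\label{cor.homeo}
For every simple pair, the map
\[H_k(B\Homeo_\partial(M_g,F_g)) \lra H_k(B\Homeo_\partial(M_{g+1},F_{g+1}))\]
is an isomorphism for $g \geq c(k+2)^2$, and for $g \geq c(k+2)$ if $\pi$ is trivial.
\end{corollary}

\begin{remark}
The plan of the proof comes from Kupers' theorem on unlinked circles in a $3$-manifold \cite{kupers}, which is also a result in codimension two. He resolves by tethered spanning disks. General position cannot separate these, so he works with a discrete complex of actual disks and modifies finitely many of them by Hatcher's surgery procedure \cite{hatcher}. He then passes connectivity along a zigzag of complexes, and restores the topology by the method of Galatius and Randal-Williams \cite{grw}.

We resolve by tethered pairs of disks spanning curves on $F$. Surgery takes care of the intersections on $F$. Those away from $F$ are dealt with by the algebra of quadratic modules over $\bZ[\pi]$, Casson's finger moves \cite{casson}, and Freedman's disk embedding theorem. The foundations needed for such arguments with homeomorphisms are surveyed in \cite{kupershomeo}.
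\end{remark}

\begin{remark}
We have no reason to think that our range is optimal, and we do not compute the stable homology. We prove nothing about smooth surfaces. The use of Freedman's theorem is essential to the argument, and Konno and Lin have shown that homological stability fails for diffeomorphism groups of $4$-manifolds \cite{konnolin}.
\end{remark}

\section{Simplicial techniques}

We collect three tools for proving that a complex is highly connected. A space is $(-1)$-connected if it is non-empty, and lower connectivity is no condition. A map \emph{kills $\pi_n$} if its composite with every map from $S^n$ is null-homotopic. The number of vertices of a simplex $\sigma$ is written $|\sigma|$. We use the \emph{realization lemma}: a map of semisimplicial spaces that is $(n-p)$-connected on $p$-simplices for all $p$ has $n$-connected realization \cite[Proposition 2.7]{grw}.

\subsection{Relations}
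A \emph{relation} between simplicial complexes $A$ and $K$ is a subspace $Z \subset |A| \times |K|$ which is a union of products $\sigma \times \tau$ of closed simplices. Its fibers are the subcomplexes
\[Z_\sigma = \{\tau \mid \sigma \times \tau \subset Z\} \subset K \qquad \text{and} \qquad Z^\tau = \{\sigma \mid \sigma \times \tau \subset Z\} \subset A.\]
The following is a variant of the nerve theorem of Mirzaii and van der Kallen \cite{mvdk}.

\begin{lemma}\label{lem.relation}
Let $n \geq 0$, and let $f \colon |K| \to Y$ be a map.
\begin{enumerate}[(a)]
\item If $Z^\tau$ is $(n-q-1)$-connected for every $q$-simplex $\tau$, then every map $S^n \to |K|$ lifts up to homotopy to $Z$.
\item Suppose that $Z_\sigma$ is $(n-\max(p,1))$-connected for every $p$-simplex $\sigma$, and that $f|_{Z_i}$ kills $\pi_n$ for every vertex $i$ of $A$. If a map $S^n \to Z$ becomes null-homotopic in $|A|$, then it becomes null-homotopic in $Y$.
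\end{enumerate}
In particular, if both hypotheses hold and $A$ is $n$-connected, then $f$ kills $\pi_n$.
\end{lemma}

\begin{proof}
Order the vertices of $A$ and $K$. Then $Z$ is the realization of $[q] \mapsto \bigsqcup_\tau |Z^\tau|$, so $Z \to |K|$ is $n$-connected in case (a). It is also the realization of $[p] \mapsto \bigsqcup_\sigma |Z_\sigma|$. In case (b), attach $(n+1)$-cells to each $|Z_i|$ to make it $n$-connected. This enlarges $Z$ to a space $Z'$, over which the map to $Y$ extends. By the realization lemma $Z' \to |A|$ is $(n+1)$-connected, so the given sphere is null-homotopic in $Z'$.
\end{proof}

\subsection{Complete joins}
A \emph{complete join} over a simplicial complex $L$ is obtained by choosing a non-empty set of labels for each vertex of $L$. Its simplices are the simplices of $L$ with a label at each vertex.

\begin{lemma}[{\cite[Proposition 3.5]{hatcherwahl}}]\label{lem.join}
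If $L$ is $n$-connected and the link of each $p$-simplex is $(n-p-1)$-connected, then every complete join over $L$ is $n$-connected.
\end{lemma}

\subsection{Restoring the topology}
Let $Y_0$ be a Hausdorff space with an open symmetric relation, called \emph{disjointness}. Suppose we are given a locally constant function $Y_0 \to \bR$ taking different values at disjoint points. Let $Y_p \subset Y_0^{p+1}$ consist of the pairwise disjoint tuples along which this function increases. Let $K$ be the complex of finite sets of pairwise disjoint points in some fixed subset of $Y_0$. The next argument is that of \cite[Section 5]{grw}.

\begin{lemma}\label{lem.top}
Suppose that $K$ is $n$-connected, and that for each $y \in Y_p$ the subcomplex of $K$ disjoint from $y$ is $(n-p-1)$-connected. Then $\|Y_\bullet\|$ is $n$-connected.
\end{lemma}

\begin{proof}
Let $D_{p,q} \subset Y_p \times K_q$ be the open subset of disjoint pairs. By \cite[Corollary 2.9]{grw}, the projection $\|D_{p,\bullet}\| \to Y_p$ is $(n-p)$-connected, because $D_{p,\bullet}$ is levelwise open and the fibers are $(n-p-1)$-connected. So $\|D_{\bullet,\bullet}\| \to \|Y_\bullet\|$ is $n$-connected. A disjoint pair spans a simplex of $Y_\bullet$. Straight lines in these simplices give a homotopy from this map to one that factors through $|K|$.
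\end{proof}

\section{The quadratic module of a simple pair}

In this section we attach a quadratic module to a simple pair, and show that its hyperbolic pairs come from trivial handles.

\begin{notation}
The group $\pi$ is generated by a meridian $t$. Let $\Lambda = \bZ[\pi]$, with involution $\bar t = t^{-1}$ and augmentation $\varepsilon \colon \Lambda \to \bZ$. Put $z = 1-t$, so that $\ker \varepsilon = z\Lambda$. The annihilator of $z$ is $\bZ\nu$, where $\nu$ is the sum of the elements of $\pi$ if $\pi$ is finite, and $\nu = 0$ otherwise.
\end{notation}

\subsection{Quadratic modules}
A \emph{quadratic module} is a $\Lambda$-module $Q$ with a form $\theta \colon Q \times Q \to \Lambda$ and a function $\mu \colon Q \to \Lambda/\{r + t\bar r\}$. The form is antilinear in the first variable and linear in the second, and we require
\begin{align*}
\theta(x,y) &= -t\,\overline{\theta(y,x)}, & \theta(x,x) &= \mu(x) - t\,\overline{\mu(x)},\\
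\mu(x+y) &= \mu(x) + \mu(y) + \theta(x,y), & \mu(rx) &= r\bar r\mu(x).
\end{align*}
A \emph{hyperbolic pair} is a pair $(x,y)$ with $\mu(x) = \mu(y) = 0$ and $\theta(x,y) = 1$. Finite sets of mutually orthogonal hyperbolic pairs are the simplices of a complex $\Hyp(Q)$. The \emph{Witt index} $w(Q)$ is the supremum of their cardinalities.

The ring $\Lambda$ is commutative and Noetherian of finite Krull dimension, so it has finite unitary stable rank. Friedrich's connectivity theorem \cite[Section 3]{friedrich}, which allows singular forms, therefore gives the following. She works with ordered sequences of hyperbolic pairs, and $\Hyp(Q)$ is a retract of her complex.

\begin{theorem}[Friedrich]\label{thm.friedrich}
There is an integer $c_0 \geq 1$, depending only on $\pi$, such that $\Hyp(Q)$ is $\lfloor \frac{w(Q)-c_0}{2} \rfloor$-connected for every quadratic module $Q$.
\end{theorem}

For a simplex $\sigma$ we have $Q = \langle \sigma \rangle \oplus \sigma^\perp$, so two orthogonal pairs are exchanged by an automorphism. Thus $\mathrm{Aut}(Q)$ is transitive on hyperbolic pairs when $\Hyp(Q)$ is connected. By induction,
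\begin{equation}\label{eq.cancel}
w(\sigma^\perp) \geq w(Q) - |\sigma| \qquad \text{if } w(Q) - |\sigma| \geq c_0.
\end{equation}

\begin{definition}
A \emph{marked surface} $S$ is a connected oriented smooth surface, homeomorphic to a compact surface with all of its boundary removed except for a non-empty finite union of open intervals. A \emph{block} in $S$ is a compact connected subsurface $T$ whose boundary is one circle, made up of an interval in $\partial S$ and a smooth properly embedded arc.

A \emph{decorated surface} $(S,Q)$ is a marked surface with a quadratic module and a surjective $\Lambda$-linear map $\partial \colon Q \to H_1(S)$, such that $\varepsilon\theta(x,y) = \partial x \cdot \partial y$. Here $t$ acts trivially on $H_1(S)$.
\end{definition}

The complement of a block is a marked surface, and $H_1(S) = H_1(T) \oplus H_1(S \setminus T)$ is an orthogonal sum. If $S'$ is a block or the complement of disjoint blocks, we put $Q(S') = \partial^{-1}H_1(S')$. The genus of $S$ is at least $w(Q)$.

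\begin{lemma}\label{lem.witt}
Let $(S,Q)$ be a decorated surface.
\begin{enumerate}[(i)]
\item Let $\sigma$ be a simplex of $\Hyp(Q)$. If $\partial u$ is orthogonal to $\partial\sigma$, then projecting $u$ to $\sigma^\perp$ changes it by an element of $zQ$. In particular $\partial u$ does not change.
\item For any quadratic module $Q'$, the kernel of a $\Lambda$-linear map $Q' \to \bZ^j$ has Witt index at least $w(Q') - 2j$.
\item If $T$ is a block of genus $r$ and $w(Q) \geq 6r$, then $w(Q(T)) \geq r-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the products of $u$ with the elements of $\sigma$ lie in $\ker \varepsilon = z\Lambda$.

For (ii) we may take $j = 1$. Given orthogonal hyperbolic pairs $(x_i,y_i)$, we may change the $x_i$ by an invertible integer matrix and the $y_i$ by its inverse transpose. One such change makes the map vanish on $x_2,x_3,\ldots$. A second, fixing the first pair, makes it vanish on $y_3,y_4,\ldots$.

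For (iii), choose an additive section of $\partial$ over $H_1(T)$. It pulls back $\varepsilon\mu \colon Q \to \bZ/2$ to a quadratic refinement of the intersection form. Any such refinement vanishes on $r-1$ of the pairs in some symplectic basis. So there are $u_1,\ldots,u_{2r-2} \in Q(T)$ with $\varepsilon\mu(u_j) = 0$, such that the $(\partial u_{2l-1},\partial u_{2l})$ are orthogonal symplectic pairs. By (ii) there are orthogonal hyperbolic pairs $(x_i,y_i)$ in $Q(S \setminus T)$ for $1 \leq i \leq 2r-2$. By (i) we may assume that the $u_j$ are orthogonal to these.

For $i<j$, the value $\theta(u_i,u_j)$ differs from the value $0$ or $1$ that we want by some $zA_{ij}$. Since $\varepsilon\mu(u_j) = 0$, we may represent $\mu(u_j)$ by some $zA_{jj}$. Choose integer combinations $u_i^*$ of the $u_j$ with $\partial u_l \cdot \partial u_i^* = \delta_{li}$, and put
\[u_j' = u_j - z\sum_{i \leq j} A_{ij}u_i^*.\]
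Expanding modulo $z^2$ shows that the errors for the $u_j'$ are of the form $z\bar z A'_{ij}$. The elements $v_j = x_j - \sum_{i \leq j} A'_{ij}y_i$ are orthogonal to all $u'_l$. They satisfy $\theta(v_i,v_j) = -A'_{ij}$ for $i<j$ and $\mu(v_j) = -A'_{jj}$. Hence the elements $u_j' + zv_j$ of $Q(T)$ form $r-1$ orthogonal hyperbolic pairs.
\end{proof}

\subsection{Handles}
We use the following facts from \cite[Sections 8.2, 9.3 and 9.5]{fq}. Connected non-compact $4$-manifolds are smoothable. Surfaces in $4$-manifolds have normal bundles, which can be prescribed near a closed subset and are unique up to ambient isotopy. Two surfaces can be made transverse by an isotopy supported in any neighborhood of their intersection. Consequently generic immersions, intersection numbers, cusp moves and finger moves work as in the smooth case, see \cite{prt}.

Fix a simple pair $(M,F)$, an orientation of $M$, a smooth structure on $F$, a normal bundle $F \times \bR^2 \subset M$, and an oriented boundary chart $\bR^2_+ = \bR \times [0,\infty) \subset F$. These give a chart $\bR^4_+ = \bR^2_+ \times \bR^2 \subset M$.

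Our model for a trivial handle is built as follows. Let $\Sigma$ be a torus with one boundary circle, with curves $a,b$ meeting once positively. Attach $2$-handles to $\Sigma \times D^2$ along $a \times \{1\}$ and $b \times \{-1\}$, framed by $\Sigma$, and call the result $W$. Then $W \cong B^3 \times [-1,1]$, and $\Sigma$ is the standard genus one surface in $B^3 \times \{0\}$. In particular $\pi_1(W \setminus \Sigma) \cong \bZ$. Extend the cores of the two $2$-handles radially to disks with boundaries $a$ and $b$, and let $D$ be the union of these disks. Since $W$ is a regular neighborhood of $D$, collapsing $D$ turns $(W,\Sigma)$ into $(D^4,D^2)$.

Remove all of $\partial W$ except the product of an open interval in $\partial\Sigma$ with the interior of $D^2$. The result $H$ is a half-space. Collapsing $D$ gives a proper map of pairs
\[\beta \colon (H,\Sigma \cap H) \lra (\bR^4_+,\bR^2_+),\]
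which is a homeomorphism away from $D$. We choose it to send $D$ to the top of the segment $I = \{0\} \times [0,1] \subset \bR^2_+$, and to be given by oriented product coordinates near $\beta^{-1}(0)$. The \emph{core} is $C = \beta^{-1}(I)$; it consists of $D$ and a tether in $\Sigma$. For $j \geq 2$ let $O_j$ be the preimage of the open $1/j$-neighborhood of $I$. The $O_j$ form a neighborhood basis of $C$, and each is a copy of $H$.

\begin{definition}
A \emph{handle} $v$ is the germ along $C$ of an open embedding $e \colon O_j \to M$ with $e^{-1}(F) = \Sigma \cap O_j$, which near $\beta^{-1}(0)$ has the form $\varphi \times \id$. Here $\varphi$ is an increasing smooth embedding in the first coordinate. We call $\varphi(0) \in \bR$ the \emph{foot} of $v$, the germ of $\varphi$ its \emph{foot germ}, and $C_v = e(C)$ its core. For a set $\sigma$ of handles, $C_\sigma$ is the union of their cores.

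A handle is \emph{tame} if near $F$ each of its two disks is the union of the normal rays given by a smooth section of $F \times S^1$ over a smooth curve.
\end{definition}

\begin{definition}
An open set $V \subset M$ is \emph{admissible} if it is the complement of finitely many cores whose intersections with $F$ are disjoint, and $\pi_1(V \setminus F) \to \pi$ is an isomorphism.
\end{definition}

These cores may intersect away from $F$. If $V$ is admissible and $v$ is a handle in $V$, then $V \setminus C_v$ is admissible. This follows from van Kampen's theorem, since $O_j \setminus \Sigma$ and $O_j \setminus (\Sigma \cup C)$ both have infinite cyclic fundamental group generated by a meridian.

\subsection{The form}
Let $V$ be admissible and $X = V \setminus F$. Let $E \subset X$ be a punctured closed tube around $F \cap V$, with radius tending to zero towards the removed cores. Tildes denote preimages in the universal cover of $M \setminus F$, so $\tilde X$ is simply connected. The module
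\[P(V) \coloneqq H_2(\tilde X,\tilde E)\]
does not depend on the radius and is natural in $V$. Let $\partial \colon P(V) \to H_1(\tilde E) \to H_1(F \cap V)$ be the boundary map followed by projection.

A full rotation of the tube lifts to a homotopy from the identity of $\tilde E$ to $t$. Given a relative cycle $y$, we close up $y - ty$ with the trace of its boundary under this homotopy. This defines a variation map $\var \colon P(V) \to H_2(\tilde X)$, and $\var y$ maps to $zy$ in $P(V)$. Writing $\lambda$ for equivariant intersection numbers, we put
\[\theta(x,y) \coloneqq \lambda(x,\var y).\]

The image of $\var y$ in $H_2(X)$ is the \emph{rim torus} over $\partial y$, that is, the circle bundle over this class. So $\varepsilon\theta(x,y) = \pm\,\partial x \cdot \partial y$, and we orient $t$ to make the sign positive. The form $\bar z\theta(x,y) = \lambda(\var x,\var y)$ is hermitian. Hence $\theta(x,y) + t\overline{\theta(y,x)}$ is annihilated by $z$. It also has augmentation zero, so it vanishes.

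The function $\mu$ involves a version of the Rokhlin form \cite{freedmankirby}. Choose a spin structure on $F$, with quadratic form $q_F$ \cite{johnson}. Together with the radial and angular directions it gives a spin structure on $E$, and so a relative class $w_2(X,E)$. Put
\[q(x) \coloneqq q_F(\partial x) + \langle w_2(X,E),x \rangle \in \bZ/2.\]
Changing the spin structure changes both terms by the same amount.

\begin{definition}
Let $Q(V) \subset P(V)$ consist of those $x$ for which there is an $m \in \Lambda$ with $m - t\bar m = \theta(x,x)$ and $\varepsilon(m) \equiv q(x)$ modulo $2$. Let $\mu(x)$ be the class of $m$.
\end{definition}

The involution $h \mapsto th^{-1}$ of $\pi$ has at most one fixed point, so $m$ is unique modulo $\{r + t\bar r\}$. We have $q(x+y) = q(x) + q(y) + \partial x \cdot \partial y$ and $q(rx) = \varepsilon(r)^2q(x)$. It follows that $Q(V)$ is a submodule, and a quadratic module. By uniqueness of normal bundles, any normal bundle may be used to compute $\theta$ and $q$.

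A \emph{spanning disk} over a simple closed curve in $F \cap V$ is a generically immersed disk $\Delta$ in the exterior of the tube, bounded by a section over that curve, with a chosen lift to $\tilde X$. Push its boundary off to lie over a parallel curve. Let $\lambda(\Delta,\Delta)$ and $e(\Delta)$ be the intersection number and normal Euler number relative to this push-off. Let $m(\Delta)$ represent Wall's self-intersection number, so that $\lambda(\Delta,\Delta) = m(\Delta) + \overline{m(\Delta)} + e(\Delta)$.

\begin{lemma}\label{lem.disks}
Let $\Delta$ and $\Delta'$ be spanning disks.
\begin{enumerate}[(i)]
\item We have $\theta(\Delta,\Delta) = z\lambda(\Delta,\Delta)$ and $q(\Delta) \equiv e(\Delta)$. Hence the class of $\Delta$ lies in $Q(V)$, and $\mu(\Delta) = zm(\Delta) + e(\Delta)$.
\item If their boundaries are disjoint and lie over curves meeting once positively, then $\theta(\Delta,\Delta') = z\lambda(\Delta,\Delta') + t^l$. The term $t^l$ depends only on the lifted boundaries, and is multiplied by $t$ when that of $\Delta'$ is.
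\end{enumerate}
\end{lemma}

\begin{proof}
The class $\var \Delta'$ is represented by $\Delta' - t\Delta'$ and an annulus going once around the circle bundle over the curve of $\Delta'$. This annulus meets the translates of $\Delta$ once for each intersection of the two curves. This proves (ii), and taking $\Delta'$ to be the push-off gives the first formula of (i).

For the second, frame $X$ along $\partial\Delta$ by the tangent and normal of the curve in $F$ and the radial and angular directions. The obstruction to extending this framing over $\Delta$ is $e(\Delta)+1$. Its difference from the spin structure on $E$ is $q_F(\partial\Delta)+1$. Their sum is $\langle w_2(X,E),\Delta \rangle$.
\end{proof}

Since $t$ generates $\pi$, every simple closed curve has a spanning disk. So $\partial \colon Q(V) \to H_1(F \cap V)$ is surjective. For a non-empty finite union of open intervals $J \subset \bR \cap V$, let $S(V,J)$ be the union of $J$ and the interior of $F \cap V$. Then $(S(V,J),Q(V))$ is a decorated surface.

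Given a handle $v$ in $V$, apply Lemma \ref{lem.disks} with a normal bundle that agrees with that of the model near the core. It shows that suitable lifts of the two disks form a hyperbolic pair. We write $\langle v \rangle \subset Q(V)$ for its span. Handles with disjoint cores have orthogonal spans, because $\var$ takes a class supported away from $C_v$ to another such class. For a set $\sigma$ of handles we write $\sigma^\perp$ for the orthogonal complement of their spans.

\begin{lemma}\label{lem.remove}
Let $\sigma$ be a finite set of handles in $V$ with orthogonal spans. Suppose that their cores are disjoint on $F$ and meet in transverse double points elsewhere. Put $V' = V \setminus C_\sigma$.
\begin{enumerate}[(i)]
\item The kernel of the surjection $\pi_1(V' \setminus F) \to \pi$ is perfect.
\item If $V'$ is admissible, then $Q(V') \to Q(V)$ has image $\sigma^\perp$. So hyperbolic pairs in $\sigma^\perp$ lift to $Q(V')$, and $w(Q(V')) \geq w(\sigma^\perp)$.
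\end{enumerate}
\end{lemma}

\begin{proof}
Put $X' = V' \setminus F$. Intersection with the disks of $\sigma$ identifies $H_2(\tilde X,\tilde X')$ with $\Lambda^{2|\sigma|}$. This is the Thom isomorphism, since the double points have codimension $4$. The form $\theta$ is unimodular on the span of these disks, so their variations map to a basis. Thus $H_2(\tilde X) \to H_2(\tilde X,\tilde X')$ is onto and $H_1(\tilde X') = 0$, which is (i).

For (ii), the image lies in $\sigma^\perp$ as before. Let $x \in \sigma^\perp$, and let $E' \subset E$ be a tube for $V'$. Then $\partial x$ lies in $H_1(F \cap V')$, so $x$ lifts to some $\hat x \in H_2(\tilde X,\tilde E')$. For each disk $\Delta$ of $\sigma$ we have $z\lambda(\Delta,\hat x) = \theta(\Delta,x) = 0$, so $\lambda(\Delta,\hat x) \in \bZ\nu$. If $\pi$ is finite, the preimage $R_\alpha$ of the rim torus over a curve $\alpha$ vanishes in $P(V)$ and satisfies
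\begin{equation}\label{eq.rim}
\lambda(\Delta,R_\alpha) = \pm(\partial\Delta \cdot \alpha)\nu.
\end{equation}
By adding such classes over the curves of $\sigma$ we make all $\lambda(\Delta,\hat x)$ zero. Then $\hat x$ comes from $H_2(\tilde X',\tilde E') = P(V')$. It comes from $Q(V')$ because $\theta$ and $q$ are natural.
\end{proof}

\subsection{Realizing hyperbolic pairs}
We need this form of the disk embedding theorem \cite[Corollary 5.1B]{fq}; see also \cite{prt} and \cite[Theorem 1.2]{kprt}.

\begin{theorem}[Freedman--Quinn]\label{thm.det}
Let $\Delta_1,\ldots,\Delta_l$ be generically immersed framed disks in a connected $4$-manifold with cyclic fundamental group, with disjointly embedded boundaries in its boundary. Suppose that all their intersection and self-intersection numbers vanish. Suppose also that there are spherical classes $G_j$ with $\lambda(\Delta_i,G_j) = \delta_{ij}$ and $w_2(G_j) = 0$. Then the $\Delta_i$ are regularly homotopic rel boundary to disjoint embedded framed disks.
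\end{theorem}

\begin{proposition}\label{prop.realize}
Let $V$ be admissible and let $T \subset S(V,J)$ be a block of genus one. Let $(x,y)$ be a hyperbolic pair in $Q(V)$ with $\partial x,\partial y \in H_1(T)$. Then there is a tame handle $v$ in $V$ with $C_v \cap F \subset T$ and $\langle v \rangle = \langle x,y \rangle$.
\end{proposition}

\begin{proof}
Represent $\partial x$ and $\partial y$ by smooth curves $a,b$ in the interior of $T$ meeting once. Choose smooth sections over them, antipodal over $a \cap b$, whose lifts represent the boundaries of $x$ and $y$ in $H_1(\tilde E)$. All lifts of a section are homologous, so we may choose lifts for which the term $t^l$ of Lemma \ref{lem.disks} is $1$. As $\tilde X$ is simply connected, they bound spanning disks $\Delta_a$ and $\Delta_b$ representing $x$ and $y$.

By Lemma \ref{lem.disks}, the numbers $\lambda(\Delta_a,\Delta_a)$, $\lambda(\Delta_b,\Delta_b)$ and $\lambda(\Delta_a,\Delta_b)$ lie in $\bZ\nu$. The first two lie in $2\bZ\nu$, since their coefficients of $1$ have the parities of $q(x) = q(y) = 0$. If $\pi$ is finite, the classes $R_a$ and $R_b$ are spherical and have zero intersections among themselves. By \eqref{eq.rim}, adding multiples of $R_b$ to $\Delta_a$ and of $R_a$ to $\Delta_b$ makes the first two numbers zero. Adding a multiple of $R_a$ to $\Delta_a$ then makes the third zero. So in all cases the three numbers vanish.

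Use cusp moves to make the coefficients of $1$ in $m(\Delta_a)$ and $m(\Delta_b)$ zero. The equation $m + \bar m + e = 0$ then says that both disks are framed and have self-intersection number zero. Up to units, $\var y$ and $\var x$ are algebraically dual to them. These classes have square zero, so $w_2$ vanishes on them. By Theorem \ref{thm.det} we may take $\Delta_a$ and $\Delta_b$ to be disjoint, embedded and framed.

Identify $(\Sigma,a,b)$ with $(T,a,b)$, and $\Sigma \times D^2$ with the tube over $T$, in the standard way near a point of $T \cap J$. Rotate the fibers away from this point so that $a \times \{1\}$ and $b \times \{-1\}$ become the two sections. Normal bundles of the disks extend this to an embedding of $W$. Its germ along $C$ is the handle we want.
\end{proof}

\section{The resolution}

A handle records one way of reversing the stabilization map. We now assemble the handles into a semisimplicial resolution and estimate its connectivity.

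\subsection{The resolution}
\begin{definition}
For $V$ and $J$ as above, $K(V,J)$ is the simplicial complex whose vertices are the handles in $V$ with foot in $J$. Its simplices are the sets of handles with disjoint cores, which we order by their feet.

If $\rho$ is a simplex of $K(M,\bR)$ or is empty, put $K_\rho = K(M \setminus C_\rho,J_\rho)$, where $J_\rho$ consists of the reals larger than all feet of $\rho$.
\end{definition}

Let $\cH$ be the group of homeomorphisms of $M$ whose restriction to $\partial M$ has compact support in the chart $\bR^3 = \partial\bR^4_+$. Put $U_\rho = M \setminus (\partial M \cup C_\rho)$. Let $\cH_\rho \subset \cH$ consist of the families of homeomorphisms with compact support in $U_\rho$, and let $G_\rho \subset \cH_\rho$ consist of those preserving $F$. Put $\cS_\rho \coloneqq \cH/G_\rho$.

\begin{definition}
Let $\cK_p(\rho)$ be the simplicial set whose $n$-simplices are the germs of families $f \cdot \sigma$, with $f$ an $n$-simplex of $G_\rho$ and $\sigma$ a $p$-simplex of $K_\rho$. The \emph{resolution} is
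\[\cX_\bullet(\rho) \coloneqq \cH \times_{G_\rho} \cK_\bullet(\rho) \lra \cS_\rho.\]
\end{definition}

For $n \geq -1$ put $r_n = 2n + c_0 + 3$ if $\pi$ is non-trivial, and $r_n = c_0 + 1$ if $\pi$ is trivial. Put $\ell_n = 8(n+2)r_n$. Then $r_n \geq 2$ and
\begin{equation}\label{eq.ell}
\ell_n - 8r_nj \geq \ell_{n-j} \geq c_0 \qquad \text{for } 0 \leq j \leq n+1.
\end{equation}
In particular \eqref{eq.cancel} applies in all estimates below.

\begin{theorem}\label{thm.resconn}
If $n \geq 0$ and $w(Q(M)) - |\rho| \geq \ell_n$, then $\|\cX_\bullet(\rho)\| \to \cS_\rho$ is $(n+1)$-connected.
\end{theorem}

\subsection{A complex of arcs}
We begin on the surface. For a marked surface $S$ and $r \geq 1$, let $\cB_r(S)$ be the complex whose vertices are the blocks of genus $r$, and whose simplices are the sets of blocks with disjoint arcs. We do not pass to isotopy classes. Two blocks with disjoint arcs are either disjoint or nested, and nested ones are isotopic.

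\begin{lemma}\label{lem.arcs}
If $S$ has genus $g$, then $\cB_r(S)$ is $\lfloor \frac{g-2r-1}{r+1} \rfloor$-connected.
\end{lemma}

\begin{proof}
Let $\bar\cB$ be the corresponding complex of isotopy classes, where endpoints may slide in $\partial S$. Putman proved the stated connectivity for the complex of isotopy classes of disjoint genus $r$ subsurfaces, each with one boundary circle and tethered to a given finite union of boundary intervals \cite[Theorem D]{putman}. The case $r=1$ is due to Hatcher and Vogtmann \cite{hv}. Taking regular neighborhoods maps that complex to $\bar\cB$, and choosing a tethered subsurface in each block gives a section. So $\bar\cB$ has the stated connectivity. By Quillen's Theorem A \cite{quillen}, it remains to show that the preimage in $\cB_r(S)$ of each closed simplex of $\bar\cB$ is contractible.

Take a finite subcomplex of the preimage. Represent the simplex by a system $\delta$ of disjoint arcs, in general position with respect to the finitely many arcs of the subcomplex. Each of the latter can be isotoped off $\delta$. If one meets $\delta$, it therefore forms a bigon with $\delta$, or a half-bigon with its third side in $\partial S$ \cite[Section 1.2]{fm}. Choose such a disk $B$ that is minimal under inclusion, taking all arcs of the subcomplex into account, and let $\alpha$ be its arc.

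If $\delta$, $\alpha$, or an arc of the subcomplex disjoint from $\alpha$ entered $B$, it would cut off a smaller such disk. So none of them does. Let $\alpha'$ be the frontier of a thin neighborhood of $\alpha \cup B$ on the side of $B$. It is isotopic to $\alpha$, is disjoint from $\alpha$ and all neighbors of $\alpha$ in the subcomplex, and meets $\delta$ fewer times. Replacing $\alpha$ by $\alpha'$ thus changes the inclusion of the subcomplex by a homotopy. After finitely many steps all arcs miss $\delta$, and the subcomplex lies in the star of an arc of $\delta$.
\end{proof}

\subsection{Adding hyperbolic pairs}
\begin{definition}
For a decorated surface $(S,Q)$, the complex $L(S,Q)$ has as vertices the triples $(T,x,y)$, where $T$ is a block of genus one and $(x,y)$ is a hyperbolic pair in $Q(T)$. Vertices span a simplex if their blocks are disjoint and their pairs are orthogonal.
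\end{definition}

For a simplex $\tau$, write $S \setminus \tau$ for the complement of its blocks. By Lemma \ref{lem.witt}(i), $(S \setminus \tau,\tau^\perp)$ is a decorated surface, and $L(S \setminus \tau,\tau^\perp)$ is the link of $\tau$.

\begin{proposition}\label{prop.l}
If $n \geq -1$ and $w(Q) \geq \ell_n$, then $L(S,Q)$ is $n$-connected. So is every complete join over it.
\end{proposition}

\begin{proof}
The second claim follows from the first, applied to links, and Lemma \ref{lem.join}.

Let $T$ be any block and $(x,y)$ a hyperbolic pair in $Q(T)$. The mapping class group of $T$ is transitive on symplectic pairs in $H_1(T)$. So there is a vertex $(T_1,x,y)$ with $T_1 \subset T$. Together with Lemma \ref{lem.witt}(iii) for $r=2$, this proves the case $n=-1$. Now let $n \geq 0$, put $r = r_n$, and assume the result for smaller $n$. We must show that the identity of $L(S,Q)$ kills $\pi_n$.

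\medskip
\textbf{Step 1: spheres that miss a large block.} Let $T$ be a block of genus $r$, and put $L_T = L(S \setminus T,Q(S \setminus T))$. We claim that $L_T \to L(S,Q)$ kills $\pi_n$.

If $\pi$ is trivial, then $Q(T)$ is orthogonal to $Q(S \setminus T)$, so $L_T$ lies in the star of a vertex $(T_1,x,y)$ as above. Otherwise we apply Lemma \ref{lem.relation} to the relation of orthogonality between $A = \Hyp(Q(T))$ and $L_T$.

For a $q$-simplex $\tau$ with $q \leq n$ we have $w(\tau^\perp) \geq 6r$. Lemma \ref{lem.witt}(iii), applied to $(S \setminus \tau,\tau^\perp)$, gives $w(Q(T) \cap \tau^\perp) \geq r-1$. So $Z^\tau = \Hyp(Q(T) \cap \tau^\perp)$ is $n$-connected by Theorem \ref{thm.friedrich}. The same holds for $A$.

For a $p$-simplex $\sigma$ with $p \leq n+1$ we have $Z_\sigma = L(S \setminus T,Q(S \setminus T) \cap \sigma^\perp)$. This comes from a decorated surface by Lemma \ref{lem.witt}(i). Its module is the kernel of a map $\sigma^\perp \to H_1(T)$, so it has Witt index at least
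\[\ell_n - (p+1) - 4r \geq \ell_n - 8r\max(p,1).\]
By \eqref{eq.ell} and induction, $Z_\sigma$ is $(n-\max(p,1))$-connected. The fiber over a vertex $(x,y)$ lies in the star of $(T_1,x,y)$ in $L(S,Q)$. This proves the claim.

\medskip
\textbf{Step 2: arbitrary spheres.} Apply Lemma \ref{lem.relation} to the relation of disjointness of blocks between $A = \cB_r(S)$ and $L(S,Q)$.

For a $q$-simplex $\tau$ with $q \leq n$, the surface $S \setminus \tau$ has genus at least $\ell_n - n - 1 \geq (n+2)(r+1)$. So $Z^\tau = \cB_r(S \setminus \tau)$ is $n$-connected by Lemma \ref{lem.arcs}, and so is $A$.

The union of the blocks of a $p$-simplex $\sigma$ consists of at most $p+1$ disjoint blocks. If $S'$ is its complement, then $Z_\sigma = L(S',Q(S'))$. By Lemma \ref{lem.witt}(ii),
\[w(Q(S')) \geq \ell_n - 4r(p+1) \geq \ell_n - 8r\max(p,1),\]
so $Z_\sigma$ is $(n-\max(p,1))$-connected by induction. The condition on vertices is Step 1.
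\end{proof}

\subsection{Finding disks}
Fix an admissible $V$ and a set of intervals $J$. Let $A$ be the complete join over $L(S(V,J),Q(V))$ in which the labels of $(T,x,y)$ are the tame handles $v$ in $V$ with $C_v \cap F \subset T$ and $\langle v \rangle = \langle x,y \rangle$. Labels exist by Proposition \ref{prop.realize}. We require the curves of a label to lie in the interior of $T$, as they do in that construction.

The disks in a simplex of $A$ may intersect. We do not try to separate them, and only arrange that their complement has the right fundamental group.

\begin{lemma}\label{lem.move}
Let $A_0 \subset A$ be a finite subcomplex. For each vertex $i$ of $A_0$, with handle $v_i$, let $\Phi_i$ be a finite union of cores disjoint from $C_{v_i}$. Then there are handles $v_i'$ in $V \setminus \Phi_i$, with the same feet and spans as the $v_i$, with the following property. For each simplex $\sigma$ of $A_0$, the set $\sigma' = \{v_i' \mid i \in \sigma\}$ satisfies the hypotheses of Lemma \ref{lem.remove}, and $V \setminus C_{\sigma'}$ is admissible.
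\end{lemma}

\begin{proof}
We move $v_i$ by isotopies of $(M,F)$ with compact support in the interior of $V \setminus \Phi_i$, keeping its intersection with $F$ inside its block. These do not change its span. Put $X = V \setminus F$ and $\Phi = \bigcup_i \Phi_i$.

\medskip
\textbf{Step 1: general position.} The sections describing the disks near $F$ are finitely many smooth curves in the $3$-manifold $F \times S^1$. Small isotopies of $F$ and rotations of the fibers make them disjoint. The open disks then meet only in a compact subset of $X$.

Now treat the handles one at a time. Move a point of each disk off $\Phi$ and the earlier disks, which form a closed nowhere dense set. Move the disks off the earlier double points, and then make them transverse to the earlier disks. In the end the open disks meet in finitely many transverse double points, and each has a point outside $\Phi$.

\medskip
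\textbf{Step 2: finger moves.} We use Casson's lemma \cite[Lecture I]{casson}. A finger move along an arc joining two sheets of a generically immersed surface adds one relation to the fundamental group of the complement: the meridians at the two ends, based using the arc, commute.

Treat the simplices in order of dimension. Vertices already have admissible complement. Write a larger simplex as $\sigma = \{i\} \cup \tau$, and let $N$ be the kernel of $\pi_1(X \setminus C_\sigma) \to \pi$. Since $\tau$ has admissible complement, $N$ is normally generated by the meridians of the disks of $i$. Since $i$ has admissible complement, it is also normally generated by the meridians of the disks of $\tau$. By Lemma \ref{lem.remove}(i), $N = [N,N]$. So $N$ is normally generated by commutators $[m,m']$, with $m$ conjugate to a meridian of $i$ and $m'$ to one of $\tau$. Finitely many suffice, as $N$ is finitely normally generated.

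Each commutator is killed by a finger move of a disk of $i$ along an arc ending on a disk of $\tau$. A disk with its double points removed is connected, so we may take the endpoint outside $\Phi$. The set $\Phi_i \cap X$ and the remaining disks are finite unions of surfaces. We may push the arc off them, one surface at a time, without changing its homotopy class in $X \setminus C_\sigma$. Perform these finger moves along disjoint arcs, with fingers so thin that each disk keeps a point outside $\Phi$. This kills $N$.

For any other simplex, each of these moves is either an isotopy or a finger move of its union of disks. The fundamental group of its complement is therefore replaced by a quotient that still maps to $\pi$. So the simplices already treated keep an admissible complement.
\end{proof}

\begin{proposition}\label{prop.k}
If $V$ is admissible, $n \geq -1$ and $w(Q(V)) \geq \ell_n$, then $K(V,J)$ is $n$-connected.
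\end{proposition}

\begin{proof}
By Proposition \ref{prop.l}, $A$ is $n$-connected. This gives the case $n=-1$. Let $n \geq 0$, and assume the result for smaller $n$ and all $V$ and $J$. Relate a simplex of $A$ to a simplex $\tau$ of $K(V,J)$ if its blocks and cores are disjoint from $C_\tau$, and call this relation $Z$.

The set $V \setminus C_\tau$ is admissible. By Lemma \ref{lem.remove}(ii) and Proposition \ref{prop.realize}, every vertex of $L(S(V,J) \setminus C_\tau,\tau^\perp)$ has a label in $V \setminus C_\tau$. So $Z^\tau$ is a complete join over this complex. If $\tau$ has dimension $q \leq n$, then $w(\tau^\perp) \geq \ell_{n-q-1}$, so $Z^\tau$ is $(n-q-1)$-connected. By Lemma \ref{lem.relation}(a), any map $S^n \to |K(V,J)|$ lifts up to homotopy to a map $f \colon S^n \to Z$.

The image of $f$ lies in a finite union $Z_0 \subset Z$ of products of simplices. Choose a finite subcomplex $A_0 \subset A$ which contains the projection of $Z_0$, and in which the projection of $f$ is null-homotopic. For a vertex $i$ of $A_0$, let $\Phi_i$ be the union of the cores $C_v$ with $(i,v) \in Z_0$. Apply Lemma \ref{lem.move}.

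Define a new relation $Z'$ between $A_0$ and $K(V,J)$ by
\[Z'_\sigma = K(V \setminus C_{\sigma'},J \setminus C_{\sigma'}).\]
It contains $Z_0$, by the choice of the $\Phi_i$. If $\sigma$ has dimension $p \leq n+1$, then Lemma \ref{lem.remove}(ii) gives
\[w(Q(V \setminus C_{\sigma'})) \geq \ell_n - (p+1) \geq \ell_{n-\max(p,1)}.\]
So $Z'_\sigma$ is $(n-\max(p,1))$-connected by induction. The fiber over a vertex $i$ lies in the star of $v_i'$. By Lemma \ref{lem.relation}(b), the image of $f$ in $|K(V,J)|$ is null-homotopic.
\end{proof}

\subsection{The proof of Theorem \ref{thm.resconn}}
The map $\|\cX_\bullet(\rho)\| \to \cS_\rho$ is a fiber bundle with fiber $\|\cK_\bullet(\rho)\|$, so we must show that this space is $n$-connected.

Let $Y_0$ be the space of triples $(j,\varphi,e)$, where $e \colon O_j \to M \setminus C_\rho$ represents a vertex of $K_\rho$ and equals $\varphi \times \id$ within distance $1/j$ of the origin. We give $e$ the compact-open topology, and $j$ and $\varphi$ the discrete one. Disjointness of cores and the foot function define a semisimplicial space $Y_\bullet$. Choosing representatives puts the vertices of $K_\rho$ into $Y_0$. The hypotheses of Lemma \ref{lem.top} hold by Proposition \ref{prop.k}, Lemma \ref{lem.remove}(ii) and \eqref{eq.cancel}. So $\|Y_\bullet\|$ is $n$-connected.

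We now use isotopy extension for locally flat pairs \cite{ek}, \cite[Section 6]{siebenmann}. It says that a continuous family of open embeddings of pairs, indexed by a simplex and equal to the inclusion at a vertex, agrees on any given compact set with a continuous family of homeomorphisms of the ambient pair.

Let $(e_{0,b},\ldots,e_{p,b})$ be a singular simplex of $Y_p$, with parameter $b$ and first vertex $b_0$. Attach an external collar to $(M,F)$. Consider the family which is the identity near $\partial M \cup C_\rho$ and is $e_{i,b}e_{i,b_0}^{-1}$ near $e_{i,b_0}(C)$. It is well defined because the foot germs are constant. By compactness it consists of embeddings of a fixed neighborhood of these sets. Extending it shows that the germ of our simplex lies in $\cK_p(\rho)$.

Taking germs therefore maps the singular complex of $Y_\bullet$ to $\cK_\bullet(\rho)$. A finite set of simplices of $\cK_\bullet(\rho)$ that is closed under faces lifts compatibly: restrict representatives to $O_j$ for one large $j$. So every map from a sphere to $\|\cK_\bullet(\rho)\|$ factors up to homotopy through an $n$-connected space. \qed

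\section{The proof of the main theorem}

We finish with Quillen's spectral sequence argument, in a form close to that of \cite{hv}. The resolution gives a spectral sequence
\[E^1_{p,q} = H_q(\cX_p(\rho)) \Longrightarrow H_{p+q+1}(\cS_\rho,\|\cX_\bullet(\rho)\|),\]
with $p \geq -1$ and $\cX_{-1}(\rho) = \cS_\rho$. Theorem \ref{thm.resconn} controls its target. To identify its first page, we need homeomorphisms that move the feet.

\subsection{Moving handles}
Let $\cD$ be the group of compactly supported diffeomorphisms of $\bR^3 = \bR \times \bR^2$ of the form $(x,\xi) \mapsto (f_\xi(x),\xi)$, with $f_\xi$ independent of $\xi$ near $0$. This set of maps is convex. Let $\Gamma$ be the discrete group of homeomorphisms of $(M,F)$ that agree near $\partial M$ with $f \times \id$ for some $f \in \cD$, extended by the identity outside the chart. We call $f$ the \emph{boundary value}.

The group $\Gamma$ acts on $K(M,\bR)$, and we write $\Gamma_\sigma$ for the stabilizer of $\sigma$. The elements of $\Gamma_\sigma$ with trivial boundary value are the vertices of $G_\sigma$. Right multiplication by $\gamma^{-1}$ gives an isomorphism $\gamma_* \colon \cS_\sigma \to \cS_{\gamma\sigma}$.

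\begin{lemma}\label{lem.local}
Let $\sigma$ be a simplex of $K(M,\bR)$ or be empty, and let $\Omega \subset U_\sigma$ be compact. Each of the following can be achieved by some $\gamma \in \Gamma$ which is the identity on $\Omega$ and lies in the identity component of $\cH$.
\begin{enumerate}[(i)]
\item Given $f \in \cD$ which is the identity near the feet of $\sigma$, the element $\gamma$ has boundary value $f$ and fixes $\sigma$.
\item Given that $v,v'$ are the last two handles of $\sigma$, in either order, the element $\gamma$ takes $v$ to $v'$ and fixes the handles of $\sigma \setminus \{v,v'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent the handles by embeddings $e_i$ of $O_j$. Take $j$ so large that their images are disjoint and miss $\Omega$, and that $e_i = \varphi_i \times \id$ within distance $1/j$ of the origin. As $O_j$ is a half-space, some homeomorphism $\eta$ of $M$, equal to the identity near $\partial M$, carries the closures of the $e_i(O_{2j})$ into the chart $\bR^4_+$.

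Let $B \subset \bR^3$ be a ball whose interior contains the feet, and in case (i) the support of $f$. Choose $0 < \delta < 1/(6j)$ so that the box $B \times [0,3\delta]$ misses $\Omega$, the $e_i(D)$ and the support of $\eta$.

Collapse each $e_i(D)$ to a point. In the quotient pair, $e_i$ becomes a chart $\bar e_i$ defined around $I$. Let $\kappa$ be a homeomorphism of $(\bR^4_+,\bR^2_+)$ with compact support in $\beta(O_{2j}) \setminus \bR^3$ and with $\kappa(I) = \delta I$. Transporting it by all the $\bar e_i$ gives a homeomorphism $\bar\kappa$ of the quotient, with
\[\bar\kappa\bar e_i = (\varphi_i \times \id)\kappa \qquad \text{near } I.\]
This takes $I$ to the vertical segment $I_i$ of length $\delta$ over the $i$th foot.

Next we choose a homeomorphism $\psi$ supported in the box. In case (i), damp $f \times \id$ linearly to the identity between heights $2\delta$ and $3\delta$. In case (ii), slide $I_v$ onto $I_{v'}$ inside $\bR^2_+$, while carrying the top of $I_{v'}$ over it to the former top of $I_v$. This can be done by a smooth isotopy which has product form near the boundary and is supported to the right of the other segments. We make it end with $\varphi_{v'}\varphi_v^{-1} \times \id$ near $I_v$, and with $\varphi_v\varphi_{v'}^{-1} \times \id$ near the top of $I_{v'}$. Let $\psi$ be the end of this isotopy on $\bR^2_+ \times \{\xi\}$ for small $\xi$, and run the isotopy back to the identity as $|\xi|$ grows.

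In both cases $\bar\kappa^{-1}\psi\bar\kappa$ permutes the collapsed points together with the germs of the charts $\bar e_i$ at them. So it lifts to an element $\gamma \in \Gamma$, which acts on the handles as required and is the identity on $\Omega$. Finally, $\eta\gamma\eta^{-1}$ has compact support in $\bR^4_+$, so it is isotopic to the identity in $\cH$ by the Alexander trick.
\end{proof}

\begin{lemma}\label{lem.trivial}
Let $\sigma$ be as in Lemma \ref{lem.local}.
\begin{enumerate}[(i)]
\item The inclusions $\cH_\sigma \to \Homeo_\partial(M) \to \cH$ are weak equivalences.
\item The group $\Gamma_\sigma$ acts trivially on $H_*(\cS_\sigma)$.
\item Let $\sigma = \rho \cup \{v,v'\}$ for an edge $\{v,v'\}$ of $K_\rho$, and let $\alpha \in H_k(\cS_\sigma)$. Then there is a $\gamma \in \Gamma_\rho$ with $\gamma v = v'$ which takes the image of $\alpha$ in $H_k(\cS_{\rho \cup v})$ to its image in $H_k(\cS_{\rho \cup v'})$.
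\end{enumerate}
\end{lemma}

\begin{proof}
The set $U_\sigma$ is the increasing union of the interiors of the manifolds $M \setminus \bigcup_i e_i(O_j)$. Each of these is obtained from $M$ by cutting off half-balls, so its inclusion into $M$ is isotopic to a homeomorphism. This gives the first equivalence in (i). The second is the inclusion of the fiber of the restriction map to the compactly supported homeomorphisms of $\bR^3$, a group that is contractible by the Alexander trick.

By (i), any $\alpha \in H_k(\cS_\sigma)$ comes from $\cH_\sigma/G_\sigma$, and hence from the cosets of homeomorphisms supported in some compact $\Omega \subset U_\sigma$. Let $\gamma$ be given by Lemma \ref{lem.local} for this $\Omega$. It commutes with these homeomorphisms, so on their cosets $\gamma_*$ is left multiplication by $\gamma^{-1}$. That map is homotopic to the identity, which proves (iii). It also proves (ii): by Lemma \ref{lem.local}(i) every element of $\Gamma_\sigma$ is the product of such a $\gamma$ and a vertex of $G_\sigma$, and the latter acts as the identity.
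\end{proof}

\subsection{Identifying the $E^1$-page}
Let $\Theta$ be the complex whose vertices are the foot germs with foot in $J_\rho$, and whose simplices are the sets of germs with distinct feet. It is contractible, since every finite subcomplex lies in a star.

\begin{proposition}\label{prop.e1}
If $w(Q(M)) - |\rho| - p \geq \ell_0$, then $\Gamma_\rho$ is transitive on the $p$-simplices of $K_\rho$. Moreover $\cX_p(\rho) \cong \bigsqcup \cS_{\rho \cup \sigma}$, with one $p$-simplex $\sigma$ of $K_\rho$ over each $p$-simplex of $\Theta$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop.k}, $K_{\rho \cup \tau}$ is connected whenever $\tau$ is empty or a simplex of $K_\rho$ with at most $p$ vertices. Applying Lemma \ref{lem.local}(ii) along edge paths shows that $\Gamma_{\rho \cup \tau}$ is transitive on its vertices. So $p$-simplices exist, and any two can be matched one vertex at a time, from left to right.

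Suppose $\gamma \in \Gamma_\rho$ takes $\sigma$ to a simplex with the same foot germs. Then its boundary value is the identity near the feet of $\rho \cup \sigma$, so by Lemma \ref{lem.local}(i) we may correct $\gamma$ to lie in $G_\rho$. Lemma \ref{lem.local}(i) for $\rho$ shows that every $p$-simplex of $\Theta$ occurs. Thus the orbits of $G_\rho$ correspond to the $p$-simplices of $\Theta$. The orbit of $\sigma$ in $\cK_p(\rho)$ is $G_\rho/G_{\rho \cup \sigma}$.
\end{proof}

\subsection{Identifying the $d^1$-differential}
\begin{proposition}\label{prop.d1}
Suppose $w(Q(M)) - |\rho| \geq \ell_0$, and let $v$ be a vertex of $K_\rho$. If $E^2_{-1,k}$ and $E^2_{0,k}$ vanish, then $H_k(\cS_{\rho \cup v}) \to H_k(\cS_\rho)$ is an isomorphism.
\end{proposition}

\begin{proof}
For each vertex $v'$ choose $\gamma \in \Gamma_\rho$ with $\gamma v' = v$. By Lemma \ref{lem.trivial}(ii), the map $\gamma_* \colon H_k(\cS_{\rho \cup v'}) \to H_k(\cS_{\rho \cup v})$ is independent of $\gamma$ and commutes with the maps to $H_k(\cS_\rho)$. These maps define a retraction $\Psi$ of $E^1_{0,k}$ onto its summand $H_k(\cS_{\rho \cup v})$. The differential $E^1_{0,k} \to E^1_{-1,k}$ factors through $\Psi$, which gives surjectivity.

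By Lemma \ref{lem.trivial}(iii), $\Psi$ vanishes on $d^1(E^1_{1,k})$. A class in $H_k(\cS_{\rho \cup v})$ that dies in $H_k(\cS_\rho)$ lies in $d^1(E^1_{1,k})$ and is fixed by $\Psi$, so it is zero.
\end{proof}

\subsection{Finishing the proof}
\begin{proposition}\label{prop.stab}
If $w(Q(M)) - |\rho| \geq \ell_k$ and $v$ is a vertex of $K_\rho$, then $H_k(\cS_{\rho \cup v}) \to H_k(\cS_\rho)$ is an isomorphism.
\end{proposition}

\begin{proof}
We use induction on $k$, for all $\rho$ at once. Foot germs and the augmentation give a map $\cX_\bullet(\rho) \to \Theta_\bullet \times \cS_\rho$. It induces a map from the row $E^1_{*,q}$ to the augmented chain complex of $\Theta$ with coefficients in $H_q(\cS_\rho)$.

Let $q<k$ and $p+q \leq k+2$. Then $\ell_k - p \geq \ell_q$ by \eqref{eq.ell}. By Proposition \ref{prop.e1} and $p+1$ applications of the inductive hypothesis, this map is an isomorphism in degree $p$. As $\Theta$ is contractible, $E^2_{p,q} = 0$ for $q<k$ and $p+q \leq k+1$.

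So no later differential hits $E^2_{-1,k}$ or $E^2_{0,k}$. By Theorem \ref{thm.resconn} the spectral sequence converges to zero for $p+q \leq k$. Hence both groups vanish, and Proposition \ref{prop.d1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Apply the above to the pair $(M_{g+1},F_{g+1})$. The $g+1$ tori carry disjoint copies of $D$, so $w(Q(M_{g+1})) \geq g+1$.

Choose the boundary chart so that the last torus, with a vertical tether, is a handle $v$. Then $U_v$ is $M_g$ with an open collar attached, and the same holds for the surfaces in them. So $\Homeo_\partial(M_g,F_g) \to G_v$ and $\Homeo_\partial(M_g) \to \cH_v$ are weak equivalences. By collars, so is $G_\varnothing \to \Homeo_\partial(M_{g+1},F_{g+1})$. With Lemma \ref{lem.trivial}(i), this identifies $s$ with $\cS_v \to \cS_\varnothing$ up to weak equivalence.

By Proposition \ref{prop.stab}, $s_*$ is an isomorphism on $H_k$ for $g+1 \geq \ell_k$. Finally, $\ell_k = 8(k+2)(2k+c_0+3)$ if $\pi$ is non-trivial, and $\ell_k = 8(k+2)(c_0+1)$ if $\pi$ is trivial.
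\end{proof}

\section{Generalizations and applications}\label{sec.applications}

We record what the proof gives for surfaces that are not presented as stabilizations, and then prove Corollary \ref{cor.homeo}.

\subsection{Surfaces of large Witt index}
The genus entered the proof only through the Witt index, and stab\-i\-li\-za\-tion raises the Witt index by at least one. So we have shown the following.

\begin{corollary}
If $(M,F)$ is a simple pair with $w(Q(M)) + 1 \geq \ell_k$, then $s_* \colon H_k(\cS(M,F)) \to H_k(\cS(M_1,F_1))$ is an isomorphism. This holds in particular whenever $M \setminus F$ is simply connected and $F$ has genus at least $\ell_k$.
\end{corollary}

\begin{proof}
Only the last claim needs comment. If $\pi$ is trivial, a section of $\partial$ embeds $H_1(F)$ in $Q(M)$, with its intersection form and a quadratic refinement. So $w(Q(M))$ is at least the genus of $F$ minus one.
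\end{proof}

\subsection{Homological stability for homeomorphisms of pairs}
\begin{proof}[Proof of Corollary \ref{cor.homeo}]
Extension by the identity gives maps between the fiber sequences
\[\cS(M_g,F_g) \lra B\Homeo_\partial(M_g,F_g) \lra B\Homeo_\partial(M_g)\]
for consecutive $g$. These are weak equivalences on bases, because $M_{g+1}$ is $M_g$ with a collar attached. In the stated range, Theorem \ref{thm.main} shows that the relative homology of the map on fibers vanishes in degrees at most $k+1$. By the relative Serre spectral sequence, the same is true of the map on total spaces.
\end{proof}

\end{document}
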